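# Surface subgroups of cubulated hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex is either virtually free or contains a quasiconvex surface subgroup. This answers Gromov's surface subgroup question for all cubulated hyperbolic groups, including $C'(1/6)$ groups, hyperbolic free-by-cyclic groups and one-relator groups with torsion.

## 1. Introduction

A *surface group* is the fundamental group of a closed orientable surface of genus at least two. Gromov asked whether every one-ended hyperbolic group contains one. Kim [Ki] studied this question for doubles of free groups along cyclic subgroups; see also [Ca, GW, KW, KO]. The main previous results are these.

- Wilton [W1] answered it for graphs of free groups with *cyclic* edge groups.
- Kahn and Markovic [KM] answered it for closed hyperbolic 3-manifolds. Their method has since been extended to other lattices.
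- Calegari and Walker answered it for random groups [CW1], and for random ascending HNN extensions of free groups and doubles of free groups with $b_2>0$ [CW2]. Calegari and Wilton treated random graphs of free groups [CWi].
- Wilton [W2] proved that a torsion-free cubulated hyperbolic group, unless it is free or the fundamental group of a closed surface, has a one-ended quasiconvex subgroup of infinite index.

Our result is the following.

**Theorem A.** *Let $G$ be a hyperbolic group acting properly and cocompactly on a CAT(0) cube complex. If $G$ is not virtually free, then $G$ contains a quasiconvex surface subgroup.*

**Corollary B.** *Each of the following groups is virtually free or contains a quasiconvex surface subgroup:*

1. *a finitely presented $C'(1/6)$ group;*
2. *a hyperbolic group $F_n\rtimes\mathbb Z$;*
3. *a finitely generated one-relator group with torsion;*
4. *a hyperbolic fundamental group of a finite graph of free groups with quasiconvex edge groups of any rank.*

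These groups are virtually cubulated by [Wi2, HaW, Wi3]. A recent preprint [O] states that all hyperbolic one-relator groups are virtually compact special. Granting this, the conclusion holds for them too.

**Corollary C.** *Let $G$ be virtually compact special and not virtually free. Then a finite-index subgroup of $G$ retracts onto a surface group or onto $\mathbb Z^2$. In particular, $G$ has positive virtual second Betti number. A virtually compact special group with free profinite completion is free.*

*Proof.* If $G$ is hyperbolic, its quasiconvex subgroups are virtual retracts [HW]. Otherwise $G$ contains $\mathbb Z^2$ ([CH]; see [W2, Corollary B]), which is a virtual retract [Mi]. The completion of the retract is a closed subgroup of $\widehat G$ with nonzero $H^2(\,\cdot\,;\mathbb F_2)$, so $\widehat G$ is not free. Thus a virtually compact special group with free completion is virtually free. It is also torsion-free, being residually finite, and so it is free. ∎

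The last statement answers Remeslennikov's question for this class of groups. We do not settle Gromov's question for hyperbolic groups that are not cubulated. Nor do we reprove [KM], which is used to cubulate closed hyperbolic 3-manifolds.

**Outline.** By [W1] it suffices to embed a non-free graph of free groups with cyclic edge groups. We assemble one from free subgroups carrying "input" and "output" curves whose sum vanishes mod 2. Inputs can be capped off with an arbitrarily small proportion of output (Proposition 3.1), and all outputs can be taken from one finite list (Proposition 3.2). A geometric series then balances inputs against outputs exactly.

To construct a cap, we fill a periodic family of lines by a Haar-random mod 2 chain. Nearly minimising the density of $-\chi$ turns this into an invariant random simply connected surface (§6). We cut that surface along rare random hyperplanes, reduce the pieces to undistorted trees (§7), and approximate the trees by a periodic one (§8).

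Gluing equations for surfaces in free groups appear in [Ca, KO, W1], and invariant measures are used to solve gluing equations in [Ag]. Sparse cuts along hyperplanes are used in [W2]. Lemma 2.2 is a Klein–Maskit combination argument, the rerouting in Lemma 5.3 is in the spirit of [MS], and the end of §6 uses the idea of Gehring's lemma.

## 2. Preliminaries

### 2.1 Quoted results

**(Q1)** A cubulated hyperbolic group is virtually the fundamental group of a compact special cube complex [Ag]. Its quasiconvex subgroups are separable [HW] and act cocompactly on convex subcomplexes [H1].

**(Q2)** [W1, Theorem A, Corollary B and §6] A one-ended hyperbolic fundamental group of a graph of free groups with cyclic edge groups contains a quasiconvex surface subgroup. A torsion-free one-ended hyperbolic group contains either a quasiconvex surface subgroup or a quasiconvex one-ended subgroup with no cyclic splitting.

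**(Q3)** [KK] If a torsion-free one-ended hyperbolic group has no cyclic splitting and has one-dimensional boundary, that boundary is a Menger curve or a Sierpiński carpet. In the second case the stabilisers of the peripheral circles are quasiconvex and virtually surface groups.

**(Q4)** [Wi1] Let $g_1,\dots,g_k$ be nontrivial elements of a free group, no two having conjugate nontrivial powers. There is $q$ such that, for all positive integers $n_i$, some finite quotient gives each $g_i$ order $qn_i$.

**(Q5)** [AHNR, Theorem 1] An infinite ergodic unimodular random rooted planar map of bounded degree has nonpositive average curvature. If the average is zero, the map is almost surely amenable. The curvature at a vertex is $2\pi-\sum\pi(1-2/\deg F)$, summed over the faces $F$ at its corners.

**(Q6)** [Sw] A subgroup of a hyperbolic group is quasiconvex if all its limit points are conical.

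**(Q7)** [Sa, Wi3] In a least-area disc diagram in a CAT(0) cube complex, the dual curves are embedded arcs, and any two cross at most once.

### 2.2 Reduction to the Menger curve

Let $G$ be as in Theorem A. By (Q1), assume that it is the fundamental group of a compact special cube complex. Take a minimal connected locally convex subcomplex with non-free fundamental group. Cutting along a hyperplane splits this group as a graph of free groups, so it has cohomological dimension two.

Apply (Q2) to a one-ended free factor. Either we are done, or we obtain a quasiconvex one-ended subgroup with no cyclic splitting. Its boundary has dimension one [BM]. By (Q3) and (Q1), only the following case remains.

> **Standing assumption.** $G$ is torsion-free and hyperbolic, it acts freely and cocompactly on a CAT(0) cube complex $X$, and $Z=\partial G$ is a Menger curve.

### 2.3 Conventions

After passing to the essential core [CS] and subdividing [H2], $X$ is essential and every nontrivial element has a geodesic axis in the 1-skeleton. Hyperplane stabilisers are then infinite, quasiconvex and of infinite index. Orient the edges of $X$ invariantly.

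Distances are measured in the 1-skeleton, and distance to a hyperplane means distance to its carrier. We write $N_r(A)$, $\Lambda(A)$ and $\operatorname{Hull}(A)$ for the neighbourhood, limit set and cubical convex hull. Chains have coefficients in $\mathbb F_2$ and may be infinite.

Let $\delta$ be a hyperbolicity constant for Gromov products on $X^{(0)}\cup Z$. Fix equivariant visual metrics on this set with $\rho_x(p,q)\asymp e^{-a(p|q)_x}$ for $p\ne q$. Define the *shadow*
$$\operatorname{Sh}_s(x,A)=\{\xi\in Z:(\xi|y)_x\le s\text{ for all }y\in A\}.$$
We use the following standard facts.

**(F1)** The hull of a quasiconvex set lies within a distance of it that depends only on the quasiconvexity constant [H1]. In particular, $\operatorname{Hull}(A)$ is uniformly close to the union of the geodesics joining points of $A$.

**(F2)** If $p$ lies on a geodesic from $x$, only boundedly many hyperplanes crossed after $p$ come closer to $x$ than $p$ does, since all such hyperplanes pass near $p$. A convex set at distance $t$ from $x$ has $\rho_x$-diameter $O(e^{-at})$. The open sets $\Lambda(W^+)\setminus\Lambda(W)$, for half-spaces $W^+$ of hyperplanes $W$, form a basis of $Z$.

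**(F3)** Given $s$, there are $R_0$ and $D$ as follows. Let $Y$ be convex, let $d(x,Y)\ge R_0-1$, and let $y\in Y$ be nearest to $x$. Then $\operatorname{Sh}_s(x,Y)$ misses $\Lambda(Y)$ and contains all $\xi$ with $(\xi|y)_x\le s-\delta$. If it meets $\operatorname{Sh}_s(x',Y)$ and $|d(x,Y)-d(x',Y)|\le1$, then $d(x,x')\le D$.

**(F4)** $Z$ is locally path connected, and no finite set separates a connected open subset. Any two paths in $Z$ can be approximated by disjoint paths [Be].

**(F5)** Fix a vertex $o$. There is $A\ge1$ such that any two points at $\rho_o$-distance $r$ from $\xi\in Z$ are joined by a path in $\{r/A\le\rho_o(\xi,\cdot)\le Ar\}$; compare [Ma]. To see this, move the base point to the point of $[o,\xi)$ at scale $r$. The two points are then a definite distance from $o$ and $\xi$. By (F4) and compactness, they are joined by a path staying a definite distance from both.

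Write $w^\pm$ for the pair of fixed points of $w\neq1$. Call $w$ *transverse* if neither lies in the limit set of a hyperplane. If one of them lies in $\Lambda(W)$, then a power of $w$ stabilises $W$, so both do. The pairs of distinct points lying in a common $\Lambda(W)$ form a closed nowhere dense set, whereas fixed pairs are dense. Hence transverse elements exist.

A *$w$-periodic path* is a map $\lambda:\mathbb R\to Z\setminus w^\pm$ with $\lambda(t+1)=w\lambda(t)$. Such paths exist by (F4).

### 2.4 Two lemmas

**Lemma 2.1.** *Let $G$ act freely and cocompactly on a graph $\Theta$. Every equivariant continuous map $\Theta\to Z$ can be approximated, uniformly on compact sets, by injective equivariant maps.*

*Proof.* The equivariant maps $\phi$ form a complete metric space. By local path connectedness, a small change on a short segment extends to a small equivariant change.

Let $I,J$ be short segments with rational endpoints and disjoint images in $\Theta/G$. By (F4), the condition $\phi(I)\cap\phi(J)=\emptyset$ is open and dense. So is the condition that $\phi(I)$ miss the fixed points of a given $g\ne1$. A map satisfying these countably many conditions is injective. Apply Baire's theorem. ∎

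**Lemma 2.2.** *Let $\Gamma$ act cocompactly on a tree, with edge stabilisers all trivial or all infinite cyclic. Let $\Gamma\to G$ embed each vertex stabiliser as an infinite quasiconvex subgroup. Suppose that compact sets $Z_e\subset Z$ are assigned equivariantly to the oriented edges so that:*

1. *$Z_e\cap Z_{\bar e}=\Lambda(\Gamma_e)$;*
2. *$\Lambda(\Gamma_v)\subset Z_e$ if $e$ ends at $v$;*
3. *$Z_f\subset Z_e\setminus\Lambda(\Gamma_e)$ if $ef$ is a reduced path.*

*Then $\Gamma\to G$ is injective with quasiconvex image.*

*Proof.* The hypotheses give $Z_f\subsetneq Z_e$ in (3). So an element hyperbolic on the tree maps some $Z_e$ properly into itself. This proves injectivity.

Let $A_v$ be the union of $\Lambda(\Gamma_v)$ and the sets $Z_f$ for $f$ leaving $v$. We claim that $A_v$ is closed. Consider distinct edges $\gamma_nf$ with $\gamma_n\in\Gamma_v$. After multiplying on the right by elements of $\Gamma_f$, we may assume that $\gamma_n^{-1}o$ subconverges to a point of $\Lambda(\Gamma_v)\setminus\Lambda(\Gamma_f)$. This point is outside $Z_f$, so $\gamma_nZ_f$ subconverges to a point of $\Lambda(\Gamma_v)$. This proves the claim.

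The closed invariant set $\bigcap_vA_v$ contains every $\Lambda(\Gamma_v)$, and hence contains $\Lambda(\Gamma)$. Points of $\Lambda(\Gamma_v)$ are conical. Any other limit point $\xi$ lies in $\bigcap Z_{e_n}$ for a ray $e_1e_2\cdots$.

Along a subsequence, write $e_n=\gamma_ne$ with $\gamma_n^{-1}\xi$ in a fixed compact subset of $Z_e\setminus\Lambda(\Gamma_e)$. That subset misses $Z_{\bar e}\supset\gamma_n^{-1}Z_{\bar e_1}$. So $\gamma_no$ stays a bounded distance from the geodesic $(\zeta,\xi)$ for every $\zeta\in Z_{\bar e_1}$. Using two such points $\zeta$ shows that $\gamma_no\to\xi$ conically. Apply (Q6). ∎

## 3. Proof of Theorem A from two propositions

A *type* is a triple $\tau=(w,K,O)$ with the following properties. The element $w$ is transverse, and $K\subset O\subset Z\setminus w^\pm$ are $w$-invariant. The set $O$ is open, $\bar K=K\cup w^\pm$ is closed, and the interior of $K$ contains a $w$-periodic path.

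A *system of ports* for $\Gamma\le G$ is a $\Gamma$-set with finitely many orbits, with the following equivariant data. Each port $i$ has a type $(w,K,O)$, a coset $h\langle w\rangle$, and a label *input* or *output*. Its stabiliser $\Gamma_i$ is generated by $hw^nh^{-1}$ for some $n\ge1$, called its *degree*. For an input put
$$\mathrm{In}_i=h\bar K,\qquad \mathrm{Out}_i=Z\setminus hO,$$
and for an output exchange these two sets. We require
$$\Lambda(\Gamma)\subset \mathrm{In}_i,\qquad \mathrm{Out}_j\subset \mathrm{In}_i\setminus\Lambda(\Gamma_i)\quad(j\ne i).\tag{3.1}$$

Total degrees are summed over orbits. The *boundary class* is the sum in $H_1(\Gamma;\mathbb F_2)$ of the generators of the $\Gamma_i$, one from each orbit. A *block* is a quasiconvex free subgroup with a system of ports that has at least one input and has boundary class zero.

**Proposition 3.1 (caps).** *Let $\tau=(w,K,O)$ be a type and let $s,R_0,\eta>0$. There are a free subgroup $P$ acting cocompactly on a convex subcomplex $Y$, a nonempty system of input ports of type $\tau$ for $P$, an integer $R\ge R_0$, and a $P$-invariant 1-cycle $c$ such that:*

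1. *every vertex of $c$ is at distance $R-1$ or $R$ from $Y$;*
2. *$\operatorname{Sh}_s(x,Y)\subset hK$ for every vertex $x$ of $c$ and every port, with coset $h\langle w\rangle$;*
3. *$c/P$ represents the boundary class in $H_1(X/P;\mathbb F_2)$;*
4. *the number of edges of $c/P$ is at most $\eta$ times the total degree.*

**Proposition 3.2 (standard outputs).** *There are constants $s,R_0$ and a finite set $\mathcal T$ of types with the following property. Given data as in Proposition 3.1 for these constants and any type $\tau$, there is a block such that:*

- *its inputs have type $\tau$, and total degree at least that of $P$;*
- *its outputs have types in $\mathcal T$, and total degree equal to the number of edges of $c/P$.*

*Proof of Theorem A.* By Lemma 2.1, a transverse element has two disjoint periodic paths. So there are types $\tau_\pm=(w,K_\pm,O_\pm)$ with $O_+\cap O_-=\emptyset$. Add them to $\mathcal T$.

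For each $\sigma\in\mathcal T$, the two propositions with $\eta=1/2$ give a block $\Gamma_\sigma$ with inputs of type $\sigma$. Let $\mu_{\sigma\tau}$ be its total output degree of type $\tau$ divided by its total input degree. The row sums of $\mu$ are at most $1/2$. If $b$ is the indicator vector of $\{\tau_+,\tau_-\}$, then
$$x=b(I-\mu)^{-1}=\sum_{k\ge0}b\mu^k$$
is a nonnegative rational solution of $x=b+x\mu$.

By (3.1), the stabilisers of distinct ports have disjoint limit sets. So by (Q4) we can pass to finite-index subgroups of the blocks in which all ports have one common degree. This preserves (3.1) and $\mu$. The boundary classes remain zero, by transfer.

For a suitable integer $M$, take copies of the blocks with $Mx_\tau$ orbits of inputs of each type $\tau$ in total. There are then $M(x_\tau-b_\tau)$ orbits of outputs of type $\tau$. Pair each output orbit with an input orbit of the same type. Pair the remaining $M$ inputs of type $\tau_+$ with the remaining $M$ inputs of type $\tau_-$.

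This defines a finite graph of free groups with cyclic edge groups. Let $\Gamma$ be the fundamental group of one component. If paired ports $i,i'$ have cosets $h\langle w\rangle$ and $h'\langle w\rangle$, then $g=hh'^{-1}$ conjugates $\Gamma_{i'}$ to $\Gamma_i$, and
$$g\,\mathrm{In}_{i'}\subset \mathrm{Out}_i,\qquad \mathrm{In}_i\subset g\,\mathrm{Out}_{i'}.$$
These elements define a homomorphism $\Gamma\to G$. Assign to each oriented edge of the Bass–Serre tree the translated set $\mathrm{In}$ of the port at its terminal vertex. By (3.1) and Lemma 2.2, $\Gamma$ embeds quasiconvexly.

The boundary classes vanish, so the sum of the edge generators lies in the kernel of the Mayer–Vietoris map. Thus $H_2(\Gamma;\mathbb F_2)\ne0$, and $\Gamma$ is not free. A one-ended free factor of $\Gamma$ is quasiconvex and is again a graph of free groups with cyclic edge groups. Apply (Q2). ∎

## 4. Proof of Proposition 3.2

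We attach a handle $t_v$ at each vertex $v$ of $c$ and use the elements $t_vt_{v'}^{-1}$ as outputs. All the choices are made once, $G$-equivariantly, before $P$ is given.

**Step 1: a universal graph.** Let $\Theta$ have two vertices over each vertex of $X$. Over each edge $xx'$ of $X$, join each vertex over $x$ to each vertex over $x'$ by two edges. Measure distances between cells of $\Theta$ in $X$. By Lemma 2.1 there is an equivariant injection $\phi:\Theta\to Z$.

There is $s_0$ such that, for any vertices $x,y$ of $X$, some $v$ over $x$ has $(\phi(v)|y)_x\le s_0$. Suppose that $v,v'$ lie over the ends of an edge $xx'$ and that $(\phi(v)|y)_x$ and $(\phi(v')|y)_x$ are at most $s_0+2$. The two arcs joining $\phi(v)$ to $\phi(v')$ meet only at their ends. By compactness, $(\cdot|y)_x$ is uniformly bounded on a fixed neighbourhood of one of them.

Adjacent vertices have equal or adjacent nearest points in $Y$. So (F3) gives constants $s,R_0,D$ and equivariant open neighbourhoods $U'_e\supset\phi(e)$ with the following property. Any $c$ as in Proposition 3.1 lifts $P$-equivariantly to $\Theta$ so that
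$$U'_e\subset\operatorname{Sh}_s(x,Y)\quad\text{for each edge $e$ of the lift, starting over $x$}.\tag{4.1}$$
In particular, edges of the lift more than $D$ apart have disjoint sets $U'_e$.

Choose equivariantly connected open sets $U_v\ni\phi(v)$ and $U_e\supset\phi(e)$ with $U_v\cup U_{v'}\subset U_e\subset U_e'$ for $e=vv'$. Since $\phi$ is injective, we can arrange that, for cells at most $D+4$ apart,
$$U_v\cap U_{v'}=\emptyset\ \ (v\neq v'),\qquad U_v\cap U_e=\emptyset\ \ (v\notin e).\tag{4.2}$$
By (4.1), these conditions hold for *all* cells of a lifted cycle $c$.

**Step 2: the types.** The closure of an injective periodic path is an arc, and some element of $G$ maps it into $U_v$. So we can choose equivariantly a transverse $g_v$ and a $g_v$-periodic path $\beta_v$ with closure in $U_v$. For $e=vv'$, join $\beta_v(0)$ to $\beta_{v'}(0)$ by a path $\alpha_e\subset U_e$ that misses the fixed points of $g_v$ and $g_{v'}$.

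Choose disjoint open neighbourhoods $V_v^\pm\subset U_v$ of the two fixed points of $g_v$, missing the incident paths $\alpha_e$. For large $n$, the elements $t_v=g_v^n$ satisfy
$$t_v^{\pm1}(Z\setminus V_v^\mp)\subset V_v^\pm .$$
Put $u_e=t_vt_{v'}^{-1}$. Its fixed pair tends to $(g_v^+,g_{v'}^+)$ as $n\to\infty$, so we may assume that $u_e$ is transverse. Let $F_e=\langle t_v,t_{v'}\rangle$, and consider the closed $F_e$-invariant set
$$\Xi_e=\Lambda(F_e)\cup F_e\cdot(Z\setminus U_e).$$

By ping-pong, $\Xi_e$ lies in the union of $Z\setminus U_e$ and the four sets $V_v^\pm,V_{v'}^\pm$. So it misses $\alpha_e$. It also lies in $g_v^\pm\cup\langle t_v\rangle(Z\setminus U_v)$. So it misses $\beta_v$, and similarly $\beta_{v'}$. The concatenation
$$\beta_v[0,n]\cdot t_v\alpha_e\cdot\big(u_e\beta_{v'}[0,n]\big)^{-1}\cdot(u_e\alpha_e)^{-1}$$
is therefore one period of a $u_e$-periodic path $\lambda_e$ missing $\Xi_e$. Apply Lemma 2.1 to the disjoint union of the graphs $G\times_{\langle u_e\rangle}\mathbb R$, over orbit representatives $e$. We may then assume that the paths $\lambda_e$ define an injection of this graph.

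Suppose that $e=e'$, or that $e,e'$ lie over distinct edges at most $D$ apart. By (4.2), $\langle F_e,F_{e'}\rangle$ is a Schottky group, free on the relevant $t_v$, with limit set in $\Xi_e\cap\Xi_{e'}$. If $e\ne e'$, then $u_e$ and $u_{e'}$ are not conjugate in it. Hence, for $f$ in this group,
$$f\lambda_e\cap\lambda_{e'}=\emptyset\quad\text{unless $e=e'$ and $f\in\langle u_e\rangle$}.\tag{4.3}$$

There are finitely many orbits of such pairs, and each of these groups acts properly discontinuously off its limit set. So we can thicken one period of each $\lambda_e$ to obtain equivariant types $(u_e,K_e,O_e)$ such that $O_e$ misses $\Xi_e$ and (4.3) holds with $O$ in place of $\lambda$. Let $\mathcal T$ consist of representatives of their finitely many orbits. Note that $F_eO_e\subset U_e$.

**Step 3: the block.** If $c=0$, then $P$ is already a block. Otherwise lift $c$ to $\Theta$. Let $F$ be generated by the $t_v$ with $v\in c$, and put $U=\bigcup_{e\subset c}U_e$. By (4.1), $U$ misses $\Lambda(P)$ and lies in $hK$ for every port of $P$.

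Apply Lemma 2.2 to the free product of $P$ with one stable letter for each vertex of $c/P$. Give the edge $(v,\pm)$ at the base vertex the set $t_v^{\pm1}(Z\setminus V_v^\mp)$, and give its reverse $Z\setminus V_v^\pm$. It follows that $P^+=\langle P,F\rangle=F\rtimes P$ is this free product and is quasiconvex.

As inputs of $P^+$, take the translates of the ports of $P$. As outputs, take the translates of the triples $(u_e,K_e,O_e)$ with $e\subset c$. Since $F$ is free on the $t_v$ and $P$ acts freely on $c$, the outputs have degree one and pairwise disjoint fixed pairs. We check (3.1).

Let $i$ be a port of $P$. Nontrivial elements of $F$ map $Z\setminus U$ into $U$, and $F\bar K_e\subset U$. So $U$ contains $\Lambda(P^+)\setminus\Lambda(P)$ and the set $\mathrm{Out}_j$ of every new port. This proves (3.1) for $i$.

Now consider the output at $e$. Split off from a reduced word in $F$ its longest prefix in $F_e$. By (4.2), this shows that $F(Z\setminus U)\subset F_e(Z\setminus U_e)$. So the set $\mathrm{Out}_j$ of every input lies in $\Xi_e\setminus u_e^\pm$, and $\Lambda(P^+)\subset\Xi_e$.

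It remains to show that $hO_{e'}\cap O_e=\emptyset$ for $h\in F$, unless $e=e'$ and $h\in\langle u_e\rangle$. Write $h=fh_0f'$ in reduced form, first taking $f\in F_e$ and then $f'\in F_{e'}$ as long as possible.

- If $h_0\ne1$, then $h_0f'O_{e'}\subset h_0U_{e'}\subset U_v$ for some $v\notin e$. So $hO_{e'}\subset\Xi_e$.
- If $h_0=1$, use (4.3) when $e,e'$ are at most $D$ apart. Otherwise use $U_e\cap U_{e'}=\emptyset$.

Finally, let $\Gamma$ be the kernel of the map $P^+\to\mathbb Z/2$ that kills $P$ and sends each $t_v$ to $1$. Keep all the inputs, but only the $\Gamma$-translates of the outputs at edges of $c$. The group $\Gamma$ is the fundamental group of two copies of $X/P$, joined by an edge at each vertex of $c/P$. The element $u_e$ is the quadrilateral formed by the two copies of $e$ and two joining edges.

Since $c$ is a cycle, these quadrilaterals sum to the two copies of $c/P$. By Proposition 3.1(3), so do the inputs, in homology. Thus $\Gamma$ is the required block. ∎

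## 5. Confining a filling

The rest of the paper proves Proposition 3.1. Fix $\tau=(w,K,O)$, $s$, $R_0$ and $\eta$. We may assume that $s\ge10\delta$ and $R_0\ge 2$. Let $\ell$ be an axis of $w$. Choose disjoint $w$-periodic paths $\lambda,\lambda^-$ in $\operatorname{int}K$, and put $O'=\operatorname{int}K\setminus\lambda^-$.

By (F2) and cocompactness, we can cover $Z\setminus(O'\cup w^\pm)$ by finitely many $\langle w\rangle$-orbits of sets $\Lambda(W^+)\setminus\Lambda(W)$, where $W^+$ misses $\ell$ and $\Lambda(W^+)$ misses $\lambda\cup w^\pm$. Call these hyperplanes $W$ the *fences*. The intersection $\mathcal D$ of the complementary half-spaces satisfies
$$\ell\subset\mathcal D,\qquad\Lambda(\mathcal D)\subset O'\cup w^\pm .$$

Suppose that $d(x_n,\ell)\to\infty$. After translation by powers of $w$, both $x_n$ and $\operatorname{Sh}_s(x_n,\ell)$ subconverge to one point outside $w^\pm$. Hence there is a function $r$ such that
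$$x\in N_k(\mathcal D),\quad d(x,\ell)\ge r(k)\quad\Longrightarrow\quad\operatorname{Sh}_s(x,\ell)\subset K.\tag{5.1}$$

Fix $R\ge\max(R_0,r(0)+1)$. By (F1), fix $R'$ such that $\operatorname{Hull}(N_R(A))\subset N_{R'}(A)$ for all convex $A$.

Following $\lambda^-$ far out in $X$ gives a $w$-periodic edge path $\ell^-$ at distance more than $R$ from $\mathcal D$. Fix a $w$-invariant 2-chain, within bounded distance of $\ell$, whose boundary is $\ell+\ell^-$. Call it the *collar* of $\ell$.

Let $\mathcal H$ consist of the fences and all hyperplanes within $R'$ of $\ell$. By transversality there is a power $w_1$ of $w$ such that, for each $W\in\mathcal H$, the sets $w_1^j\Lambda(W)$ are pairwise disjoint. Let $W_1,\dots,W_N$ represent the $\langle w_1\rangle$-orbits in $\mathcal H$. A *star* is a $G$-translate of one of the collections $\{\ell\}\cup\langle w_1\rangle W_i$.

We now introduce a large parameter $L$. All other constants in this section are independent of $L$.

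**Lemma 5.1.** *For each $i$ there is a finite-index subgroup $G_i\ni w_1$ such that:*

- *the $G_i$-translates of $\ell$ and $W_i$ meeting any given ball of radius $L$ lie in one $G_i$-translate of the star $\{\ell\}\cup\langle w_1\rangle W_i$;*
- *$d(\ell,g\ell)>L$ for $g\in G_i\setminus\langle w_1\rangle$.*

*Proof.* Choose a closed neighbourhood $E$ of $\Lambda(W_i)$ whose $\langle w_1\rangle$-translates are disjoint and miss $w^\pm$. Put $E'=w^\pm\cup\bigcup_{j\ne0}w_1^jE$.

As $h\to\infty$ in $\operatorname{Stab}(W_i)$, the sets $hE'$ shrink towards points of $\Lambda(W_i)$. By residual finiteness, there is a finite-index subgroup $H$ of this stabiliser such that $hE'$ is contained in $E$, and is as small as we like, for all $h\in H\setminus\{1\}$. By Lemma 2.2, $J=\langle w_1\rangle*H$ is quasiconvex.

The vertices of the Bass–Serre tree of $J$ correspond to translates of $\ell$ and $W_i$. Suppose that a hyperplane vertex lies strictly between two of them. After translation their limit sets lie in $E'$ and $hE'$ for some $h\in H\setminus\{1\}$. For suitable $H$ they are therefore more than $2L$ apart. This proves both assertions for $J$.

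The group $J$ acts cocompactly on $J\ell\cup JW_i$. So the elements of $G$ moving this set to within $2L$ of itself form finitely many double cosets of $J$. By separability, some finite-index $G_i\ge J$ avoids all of these except $J$. ∎

Put $G_0=\bigcap G_i$. From now on, a *line* means a $G_0$-translate of $\ell$. Let $X_0$ be the union of the cubes crossed by no $G_0$-translate of a fence. Its components are convex. It contains all the lines, and the component containing $g\ell$ lies in $g\mathcal D$.

Call a hyperplane *eligible* if it is not in $G_0\mathcal H$. Eligible hyperplanes are more than $R'$ from every line.

**Lemma 5.2.** *There is $L_1$ such that, if $L\ge L_1$, every geodesic of length $L_1$ in one side of the carrier of a hyperplane crosses an eligible hyperplane.*

*Proof.* A hyperplane with a large projection to $\ell$ passes near $\ell$, so it belongs to one of finitely many $\langle w\rangle$-orbits. By transversality, the projections of all hyperplanes to $\ell$ therefore have uniformly bounded diameter. So any hyperplane crosses at most $C_1$ members of any star, for a constant $C_1$. By Lemma 5.1 we can take $L_1=NC_1+1$. ∎

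**Lemma 5.3.** *For large $L$, the sum of all the lines bounds a 2-chain in $X_0$.*

*Proof.* Let $\mathcal D_0$ be the component of $X_0$ containing $\ell$. It suffices to find a continuum in $\Lambda(\mathcal D_0)$ containing $w^\pm$. Indeed, a finitely supported 1-cocycle on $\mathcal D_0$ is the coboundary of a function that extends continuously to $\Lambda(\mathcal D_0)$. This function is constant on the continuum, so the cocycle vanishes on $\ell$. The same holds for every line, and duality gives the chain.

*Covering the obstacles by separated balls.* Fix $o\in\ell$. The *top* of a translate of $\ell$ or of a hyperplane is a point of it nearest to $o$. There is $C$ such that, in any star with axis $g\ell$, all but $C$ of the hyperplanes have their tops within $C$ of $g\ell$. Indeed, this holds for each hyperplane whose projection to $g\ell$ is far from that of $o$.

Call $W$ *new* if $W\in G_iW_i\setminus\langle w_1\rangle W_i$ for some fence $W_i$. If $W$ lies in a $G_i$-translate of the $i$th star whose axis passes within $C$ of the top of $W$, mark the top of that axis. Otherwise mark the top of $W$.

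Every geodesic from $o$ that crosses $W$ passes uniformly near its mark. By Lemma 5.1, the marks are more than $L$ from $\ell$, and a ball of radius $L$ contains at most $M=N(C+1)$ of them.

Given $D_1$, take $L\ge7MD_1$. Move the marks towards $o$, one at a time, each by one of the distances $0,3D_1,\dots,3MD_1$. Each nearby mark excludes at most one choice. So we can make the resulting points $x_j$ pairwise more than $D_1$ apart.

The limit sets of the far sides of the new hyperplanes are now covered by open $\rho_o$-balls $B(\xi_j,r_j)$. Here $r_j\asymp e^{-a\,d(o,x_j)}$, and $[o,\xi_j)$ passes uniformly near $x_j$. Order the balls by decreasing radius. Put $T=100A^2$, with $A$ from (F5). For $D_1$ large,
$$i<j,\quad\rho_o(\xi_i,\xi_j)\le Tr_i\quad\Longrightarrow\quad r_j\le r_i/T.\tag{5.2}$$

Let $\Omega\subset Z\setminus w^\pm$ be a $w$-invariant open neighbourhood of the sets $\Lambda(W^+)$ of the fences, with closure missing $\lambda$. Each $B(\xi_j,6A^2r_j)$ lies in a shadow $\operatorname{Sh}_{s'}(x_j,\ell)$ with $s'$ uniform. By the argument for (5.1), when $L$ is large none of these larger balls meets $w^\pm$, and none meets both $\lambda$ and $\Omega$.

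*Rerouting.* Start with the path $\lambda_0=\lambda\cup w^\pm$. If $\lambda_{j-1}$ meets $\bar B(\xi_j,2Ar_j)$, use (F5) to replace the part between its first and last visits by a path in $\{2r_j\le\rho_o(\xi_j,\cdot)\le2A^2r_j\}$. Call the result $\lambda_j$. It stays at least $2r_j$ from $\xi_j$.

For $n>j$, a point $p\in\lambda_n\setminus\lambda_j$ is joined to $\lambda_j$ by a chain of intersecting balls $\bar B(\xi_k,2A^2r_k)$, with indices increasing from some $k_1>j$. By (5.2), this chain has diameter at most $5A^2r_{k_1}$.

Taking $j=0$ shows that $\lambda_n$ misses $\Omega$. If $j\geq1$ and $p\in B(\xi_j,r_j)$, then (5.2) gives $r_{k_1}\le r_j/T$. So $p$ is within $r_j/20$ of $\lambda_j$, a contradiction.

A subsequential Hausdorff limit of the $\lambda_n$ is therefore a continuum that contains $w^\pm$ and misses $\Omega$ and every $B(\xi_j,r_j)$. Rays from $o$ to its points stay in $\mathcal D_0$. ∎

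Fix $L$ satisfying Lemma 5.3 and much larger than $L_1$, $r(0)$, $r(R)$, $\delta$ and the width of the collar.

## 6. A random simply connected filling

A *filling* consists of a finite number $m(\sigma)$ of copies of each square $\sigma$ of $X_0$, one copy of each line, and, over each edge of $X_0$, a pairing of all the sides and line edges there. Gluing gives a surface $S$, tiled by squares, and a finite-to-one map $f:S\to X_0$. Since the lines are disjoint, $\partial S$ consists exactly of the lines.

All random objects below have $G_0$-invariant joint laws. Arbitrary choices are made with independent random labels. The *density* $\|A\|$ of a random family of objects lying over cells of $X$ is the expected number lying over a fixed set of $G_0$-orbit representatives.

We use the mass transport principle [AL] freely. It implies that a random graph with only infinite components has edge density at least its vertex density.

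**Proposition 6.1.** *There are $\nu\in(0,1)$ and a random filling $S$ with no closed component such that every simple cycle of $S$ bounds a least-area disc in $S$, and $\mathbb E\,m(\sigma)^{1+\nu}<\infty$ for every $\sigma$.*

Least area refers to all disc diagrams in $X$ with the given boundary. Such diagrams can be taken in $X_0$, and have area at most a constant $K_0$ times their perimeter.

*Proof.* Call a random filling *admissible* if it has no closed component and its squares have finite density. Put
$$\kappa(S)=\|\text{edges}\|-\|\text{vertices}\|-\|\text{squares}\|=\|\text{squares}\|-\|\text{vertices}\|+\text{const}.$$

**Step 1: admissible fillings exist, and $\kappa\ge0$.** The chains provided by Lemma 5.3 form a coset of a compact group, and its Haar measure is $G_0$-invariant. Take a random such chain, pair the sides at random, and delete closed components.

Given an admissible $S$, take a random spanning forest of its 1-skeleton with only infinite trees, such as the wired minimal spanning forest. Its edges have density at least that of the vertices.

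Join squares across the remaining edges. A finite set of squares has nonzero boundary, and this boundary cannot lie in a forest. So each resulting component is infinite or meets a remaining edge of $\partial S$. Hence the remaining edges have density at least that of the squares, and $\kappa(S)\ge0$.

**Step 2: tightening.** Call $S$ *$n$-taut* if every simple cycle of length at most $n$ bounds a least-area disc. We claim that an admissible filling can be made $n$-taut without increasing $\kappa$.

Attach a half-plane along each line, so that all cycles are interior. Use two moves.

1. Replace an embedded disc of perimeter at most $n$, not of least area, by a least-area diagram.
2. Cut along a simple cycle of length at most $n$ that bounds no disc, and fill the one or two new boundary circles with least-area diagrams.

Gluing in a singular diagram has the same topological effect as gluing in a disc. So both moves produce fillings.

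Work in rounds. In each round, consider the moves of one kind that involve at most $j$ cells, letting each kind and each $j$ recur infinitely often. Perform those moves whose random labels are smaller than the labels of all the moves they meet. Then delete closed components.

Moves of the first kind preserve $\kappa$ and reduce area. In a round of the second kind, each new disc raises $\chi$ by one. A deleted component containing $k$ new discs has $\chi\le k$, because it is not a sphere with just one new disc. So $\kappa$ falls by at least the density of the new discs that survive.

Since $\kappa\ge0$, these discs have finite total density. Each has area at most $2K_0n$. Therefore the moves of the first kind also have finite total density, and so do all the squares ever present at the end of a round. The process thus stabilises locally, almost surely, and densities converge.

If a short cycle in the limit bounded no least-area disc, one fixed move would be available at all late stages, with the same competitors. It would almost surely have been performed. So the limit is $n$-taut.

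**Step 3: negative curvature.** For a random set $B$ of squares, let $\partial B$ be the set of their sides not paired within $B$. Let $V_B$ be the set of interior vertices all of whose corners are in $B$. We claim that there are $n_0$ and $\theta>0$ such that, in any admissible $n_0$-taut filling,
$$\|\partial B\|\le\theta\|B\|\quad\Longrightarrow\quad\|V_B\|\le(1-\theta)\|B\|.\tag{6.1}$$

Otherwise there are $n$-taut $S_n$ and sets $B_n$ with $\|\partial B_n\|/\|B_n\|\to0$ and $\liminf\|V_{B_n}\|/\|B_n\|\ge1$. Root the dual graph of $B_n$ at a typical square, and pass to a local weak limit. This is a unimodular 4-regular map $\mathcal M$, possibly with infinite faces. It is infinite, since no $S_n$ has a closed component.

For large $n$, a simple dual cycle of length $k$ in $S_n$ is null-homotopic within $O(k)$ squares, so it bounds a disc of that size. Hence $\mathcal M$ is planar. Orient it at random.

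The sum of $1/\deg F$ over the four corners at the root is bounded and continuous, so its expectation is at least $1$. Thus $\mathcal M$ has nonnegative average curvature. By (Q5), applied to the ergodic components, $\mathcal M$ is almost surely amenable.

So there is a finite pattern $A$ of squares with $|A|>K_0|\partial A|$ that occurs in $S_n$ for arbitrarily large $n$. But $\partial A$ is an edge-disjoint union of simple cycles, and $A$ is the mod 2 sum of the discs they bound. This gives $|A|\le K_0|\partial A|$, a contradiction.

**Step 4: multiplicities.** For $n\ge n_0$, choose an admissible $n$-taut $S_n$ with $\kappa(S_n)\le\inf\kappa+1/n$. For $t\ge1$, let $B$ consist of all the squares over those $\sigma$ with $m(\sigma)>t$. Let $p(t)$ be the density of these $\sigma$. Each side in $\partial B$ is paired with a line edge or with a side of a square of multiplicity at most $t$. So $\|\partial B\|=O(tp(t))$.

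Delete $B$, and put back one square over each such $\sigma$ of odd multiplicity. Pair the loose sides arbitrarily and delete closed components.

The surgery loses vertices of density at most $\|V_B\|+2\|\partial B\|$. Each closed component has $\chi\le2$ and contains a new square or a newly paired side. The new filling is therefore admissible, with
$$\kappa\le\kappa(S_n)-(\|B\|-\|V_B\|)+O(tp(t)).$$
It follows that $\|B\|-\|V_B\|\le O(tp(t))+1/n$. Whether or not the hypothesis of (6.1) holds, we obtain
$$\|B\|\le C\,t\,p(t)+C/n,\tag{6.2}$$
with $C$ independent of $n$ and $t$.

Taking $t=1$ bounds the density of squares in $S_n$. So a subsequence converges in law to a random filling $S$. It has no closed component and is $n$-taut for every $n$.

For $S$, put $g(t)=\int_t^\infty p$. By (6.2) and Fatou's lemma, $g(t)\le Ctp(t)=-Ctg'(t)$ almost everywhere. Hence $g(t)=O(t^{-1/C})$, and any $\nu<\min(1,1/C)$ works. ∎

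Fix this $S$. Its components are simply connected, and they become planes when half-planes are attached. So each component is exhausted by embedded discs. By (Q7), the dual curves of $S$ are properly embedded, none is closed, and any two cross at most once. Each separates its component.

It follows that a geodesic in $S$ crosses each dual curve at most once. Indeed, an innermost double crossing could be shortened by following the side of that curve. Consequently:

**(C)** If the edges dual to any set of curves are deleted, each remaining component is convex in $S$ and contains the discs bounded by its cycles.

## 7. Cutting the filling into trees

### 7.1 Pieces and their cost

Select each eligible hyperplane with probability $\varepsilon>0$, independently of the others and of $S$. The selected hyperplanes cut $X$ into convex *regions* $\mathcal C$. Put $\mathcal C^+=\operatorname{Hull}(N_R(\mathcal C))\subset N_{R'}(\mathcal C)$.

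A *piece* $\Pi$ is a component of $f^{-1}(\mathcal C^+)$, labelled by its region $\mathcal C$. Pieces are convex in $S$ by (C). A vertex of $S$ lies in boundedly many pieces. Each line lies in one region and meets only one piece, which contains it.

A *partition* is a random family of connected subgraphs that partitions the vertices of each piece, with each line contained in one member. Let $Q\subset\Pi$ be a member that contains a line. Define:

- $Y_Q=\operatorname{Hull}(f(Q))\cap\mathcal C$;
- $z_Q$ to be the sum of $f_*\Pi$ and the collars of the lines of $\Pi$ not in $Q$, restricted to the squares whose vertices lie in $N_R(Y_Q)$;
- $c_Q=\partial z_Q+(\text{the sum of the lines of }Q)$.

Here $f_*\Pi$ is the mod 2 sum of the images of the squares of $\Pi$. These objects have three properties.

**(P1)** $Y_Q$ is convex, lies in $X_0$ and contains the lines of $Q$. Also $f(Q)\subset N_{R'}(Y_Q)$.

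**(P2)** Every vertex of $c_Q$ is at distance $R-1$ or $R$ from $Y_Q$.

**(P3)** For each line $g\ell$ of $Q$, the vertices of $c_Q$ within $r(R)$ of $g\ell$ lie in $g\mathcal D$.

For (P1), the nearest point of $\mathcal C$ to a point of $f(Q)$ lies on a geodesic from that point to a line of $Q$.

For (P2), take an edge with both ends within $R-1$ of $Y_Q$. The restriction removes no square at this edge. Over this edge, $\Pi$ has no boundary other than lines. The outer curve of the collar of a line $g'\ell\subset\Pi$ is more than $R$ from $g'\mathcal D\supset Y_Q$. So the edge has coefficient zero in $c_Q$.

For (P3), note that $f(\Pi)\subset g\mathcal D$, and that the collars of other lines are far from $g\ell$.

The *cost* of a partition is the density of the pairs $(Q,e)$ with $e$ an edge of $c_Q$. For the partition into whole pieces, every edge of $c_\Pi$ lies in $f(\Pi)$ but not in $\mathcal C$. So it is within $R'$ of a selected hyperplane. By independence,
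$$\text{the partition into whole pieces has cost }O(\varepsilon).\tag{7.1}$$

### 7.2 Continuity of the cost

A hyperplane *$k$-splits* a set if the set has vertices on both sides of it at distance more than $R'+k$. A set that is 0-split by a selected hyperplane lies in no $\mathcal C^+$.

**Lemma 7.1.** *Given $k$, the following holds for large $T$. An edge path $\gamma$ in $X$ with $d(x,\gamma)\ge T$ and $\rho_x$-diameter at least $T^{-3}$ is $k$-split by at least $T^2$ eligible hyperplanes.*

*Proof.* Put $t=\lfloor T/2\rfloor$, and let $y\in\gamma$. By (F2), some hyperplane $V$ separates $x$ from $y$ and has $t\le d(x,V)\le t+O(1)$. Its far side has diameter $O(e^{-at})$, so $\gamma$ crosses $V$. Let $y'$ be a vertex of $\gamma$ on the near side of the carrier of $V$.

Some geodesic from $x$ to $y'$ ends with a segment of length at least $T/2-O(1)$ in that side of the carrier. By Lemma 5.2 and (F2), it crosses an eligible hyperplane $V'$ with $d(x,V')\ge t$ and $d(y',V')>R'+k$.

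The $(R'+k+1)$-neighbourhood of the far side of $V'$ lies within $\rho_x$-distance $O_k(e^{-at})$ of $y$. So it does not contain $\gamma$, and $V'$ $k$-splits $\gamma$.

The steps of $\gamma$ have $\rho_x$-length $O(e^{-aT})$. Varying $y$ therefore gives at least a constant times $T^{-3}e^{at}$ distinct hyperplanes $V'$. ∎

Let $I(y,y')$ be the union of the geodesics from $y$ to $y'$ in $S$. Call a path *$k$-straight* if each subpath, with ends $y,y'$, maps into $N_k(f(I(y,y')))$. A partition is *$k$-straight* if any two vertices of a member are joined by a $k$-straight path in that member.

**Lemma 7.2.** *Fix $\varepsilon$ and $k$. Let $\mathcal Q$ and $\mathcal Q_n$ be $k$-straight partitions, with $\mathcal Q_n$ obtained from $\mathcal Q$ by deleting edges. Suppose that almost surely each edge is deleted for only finitely many $n$. Then the cost of $\mathcal Q_n$ tends to the cost of $\mathcal Q$.*

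*Proof.* Fix a vertex $x$ of $X$. Call a vertex $y$ of $S$ a *$T$-witness* if there is $y'$ in a common piece with $y$ such that $f(y),f(y')\in B(x,2T)$ and $f(I(y,y'))$ is 0-split by at least $T^2$ eligible hyperplanes.

Given $S$, a pair with these last two properties lies in a common piece with probability at most $(1-\varepsilon)^{T^2}$. Let $M_T$ be the number of vertices over $B(x,2T)$. Proposition 6.1 gives $\mathbb EM_T^{1+\nu}\le e^{O(T)}$. The expected number of $T$-witnesses is at most
$$\mathbb E\min\big(M_T,\ M_T^2(1-\varepsilon)^{T^2}\big)\le(1-\varepsilon)^{\nu T^2}\,\mathbb EM_T^{1+\nu},$$
which is summable in $T$. Fix a large $T_0$, and let $\mathcal W$ consist of all witnesses and all vertices over $B(x,T_0)$. Then $\mathbb E|\mathcal W|<\infty$.

*Claim: a member $Q$ of a $k$-straight partition with $x\in N_R(Y_Q)$ meets $\mathcal W$.*

We may suppose that $f(Q)$ misses $B(x,T_0)$. By (F1), $Q$ contains a $k$-straight path whose image $\gamma$ has $\rho_x$-diameter at least a constant depending on $R$. With $T=d(x,\gamma)\geq T_0$, this diameter is at least $T^{-2}$.

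Divide $\gamma$ into three consecutive subpaths, each of diameter at least $T^{-2}/4$. If an outer one misses $B(x,2T)$, replace $\gamma$ by it. Since $T$ at least doubles, the lower bound $T^{-2}$ persists. Repeat until both outer subpaths meet $B(x,2T)$.

We then have a subpath with ends in $B(x,2T)$ to which Lemma 7.1 applies. By straightness, its initial vertex is a $T$-witness. This proves the claim.

So the number of members $Q$ for which $c_Q$ contains a given edge at $x$ is $O(|\mathcal W|)$, uniformly in $n$.

Let $Q\in\mathcal Q$ meet $\mathcal W$. For large $n$, the finite set $Q\cap\mathcal W$ lies in a single $Q_n\in\mathcal Q_n$, and these members exhaust $Q$. The hull of a set is the union of the hulls of its finite subsets. So on any fixed ball, $Y_{Q_n}$ and the lines of $Q_n$ eventually agree with $Y_Q$ and the lines of $Q$. Hence $c_{Q_n}$ eventually agrees with $c_Q$ near $x$. Apply dominated convergence. ∎

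### 7.3 Trees

**Proposition 7.3.** *There are partitions of arbitrarily small cost whose members are trees of bounded degree, on which $f$ is a quasi-isometric embedding. For each such partition the degree bound and the constants are deterministic.*

*Proof.* Fix a small $\varepsilon$, using (7.1). We modify the partition into pieces three times, changing its cost arbitrarily little.

**Step 1: cutting long dual arcs.** A dual curve meets a piece in an arc, by convexity. Almost surely all these arcs are finite. Indeed, a dual ray has unbounded image in a hyperplane, so by Lemma 5.2 it is 0-split by infinitely many eligible hyperplanes.

In each piece, delete the edges dual to those arcs that map to eligible hyperplanes and have image of diameter more than $k$. No line edge is deleted. By (C), the resulting partition is 0-straight. By Lemma 7.2, we may fix $k$ so that the cost has changed very little.

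Regard a member $Q$ as a square complex. Call an edge of $Q$ *free* if it borders a square of $S$ that is not in $Q$. We claim that each square of $Q$ is joined to a free edge by a gallery (a sequence of adjacent squares) in $Q$ whose image has diameter at most a constant $k_1$.

A dual curve through the square is either infinite or joins two lines. These lines are distinct, since lines are geodesics. In both cases the image of the curve is long. So by Lemma 5.2 it crosses a curve over an eligible hyperplane before its image has travelled farther than $L_1+2$. Turn onto that second curve, which misses $\partial S$, and stop on first leaving $Q$. This proves the claim.

**Step 2: spanning trees.** Using residual finiteness, take a random colouring of the vertices of $X$ by finitely many colours, with vertices of the same colour more than $4k_1$ apart. We give every square of $Q$ an *exit* edge, treating the colours in turn.

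For each $x$ of the current colour, consider the squares over $B(x,k_1)$ that have no exit yet. If such a square can reach a free edge, or a square with an exit, by a gallery of such squares, let its exit be the first edge crossed by a shortest such gallery.

Every square receives an exit. Following exits leads to a free edge, through a gallery with image of uniformly bounded diameter.

Delete all the exits from the 1-skeleton of $Q$. No cycle remains, since the disc that it bounds would lie in $Q$ and have no way out.

For a square $\sigma$, the squares whose exit paths pass through $\sigma$ form a finite set with uniformly bounded image. The boundary of this set contains the exit of $\sigma$ and no other exit. So it provides a bypass for that edge.

We thus obtain a spanning tree of $Q$ containing its lines. These trees, and all their subtrees, are $k_2$-straight for a fixed $k_2$. Vertex sets and lines are unchanged, so the cost is unchanged.

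**Step 3: removing distortion.** Call an edge *ordinary* if it is not on a line. Choose parameters $q>0$, $m$ and $K_1$. Delete each ordinary edge independently with probability $q$. Also delete each ordinary edge with an end over a vertex of $X$ that has more than $m$ preimages in the forest.

Call a remaining reduced path *bad* if it has more than $K_1(d+1)$ ordinary edges, where $d$ is the distance between the images of its ends. At most $m$ non-isolated vertices lie over any vertex of $X$. So bad paths have density at most
$$m^2\sum_{d\ge0}e^{O(d+1)}(1-q)^{K_1(d+1)},$$
which tends to $0$ as $K_1\to\infty$. Delete one ordinary edge from each bad path.

The density of all deleted edges can thus be made arbitrarily small. Along a sequence of parameters for which it is summable, Lemma 7.2 applies. Fix parameters for which the cost has changed very little.

A reduced path now has $O(d+1)$ ordinary edges, and it meets each line in at most one segment. Distinct lines have uniformly bounded projections to one another. Close up the image of the path with a geodesic, and project the rest of this loop to one of its lines. This shows that each line segment has length $O(d+1)$.

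So every reduced path has length $O((d+1)^2)$. The proof of the Morse lemma [BH, III.H.1.7] needs only such a polynomial bound, and it shows that the geodesic between the ends stays uniformly close to the image of the path. Points of the path near consecutive vertices of that geodesic are then joined by subpaths of bounded length. Hence the path has length $O(d+1)$. ∎

## 8. Proof of Proposition 3.1

Let $|w|$ be the translation length of $w$. By Proposition 7.3, choose a partition into trees with
$$\text{cost}<\frac{\eta}{|w|}\,\|\text{line edges}\|.\tag{8.1}$$
Discard the trees that contain no line. By (F1), the objects $Y_Q,z_Q,c_Q$ lie within a uniform distance $D_2$ of $f(Q)$.

**Finite patterns.** Fix $D_3$ much larger than $D_2$, $R'$ and $r(R)$. Label each vertex $y\in Q$ by $f(y)$, by its line edges, and by the restrictions of $Y_Q,z_Q,c_Q$ to $B(f(y),D_3)$. The *pattern* of a vertex is its labelled ball of radius $n$ in $Q$, up to the action of $G_0$. The pattern of an edge is the union of the balls of radius $n-1$ about its ends, with the edge distinguished. There are finitely many patterns.

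The densities of the vertex patterns satisfy one homogeneous integral linear equation for each edge pattern. This equation says that the edge pattern leaves vertices as often as it enters them.

Share each edge of $c_Q$ equally among the vertices of $Q$ that map within $D_2$ of it. For large $n$, both the cost and the density of line edges then become linear functions of the pattern densities. So the equations have a nonnegative integer solution that satisfies the strict inequality (8.1) and uses only patterns that occur.

Take that many vertices of each pattern, and pair the half-edges with matching patterns. This gives a finite graph mapping to $X/G_0$. Some component still satisfies (8.1). Let $P$ be its fundamental group. Its universal cover $\widetilde Q$ maps equivariantly to $X$. By induction on the radius, the labelled $n$-balls of $\widetilde Q$ have the prescribed patterns.

**The group and the cycle.** For large $n$, the local-to-global principle for quasigeodesics shows that $\widetilde Q\to X$ is a quasi-isometric embedding, with constants independent of $n$. So $P$ embeds in $G_0$ as a quasiconvex free subgroup.

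Moreover, for large $n$, vertices whose labels overlap in $X$ lie in a common $n$-ball. So the labels agree on overlaps. They define $P$-invariant, cocompact objects $Y,z,c$ and a nonempty family of distinct lines. Locally these agree with translates of $Y_Q,z_Q,c_Q$ and the lines of $Q$.

By (P1), $Y\subset X_0$ is connected and locally convex, hence convex, and it contains these lines. Properties (P2) and (P3) are local, so they persist. So does the equation
$$\partial z=c+\text{(the sum of the lines)}.$$

**The ports.** Give $P$ one input port of type $\tau$ for each of its lines $g\ell$, where $g\in G_0$, with coset $g\langle w\rangle$. This is well defined by Lemma 5.1. The number of line edges modulo $P$ is $|w|$ times the total degree. This proves conclusions (1), (3) and (4).

For each of these lines we have $Y\subset g\mathcal D$. Let $x$ be a vertex of $c$.

- If $d(x,g\ell)\le r(R)$, then $x\in g\mathcal D$ by (P3), and $d(x,g\ell)\ge R-1\ge r(0)$.
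- Otherwise, $x\in N_R(g\mathcal D)$ and $d(x,g\ell)\ge r(R)$.

In both cases (5.1) gives $\operatorname{Sh}_s(x,Y)\subset\operatorname{Sh}_s(x,g\ell)\subset gK$. This is conclusion (2).

It remains to verify (3.1). First, $\Lambda(P)=\Lambda(Y)\subset g\bar K$. Next, let $g'\ell$ be another of the lines, and let $x\in Y$ be a middle vertex of a shortest geodesic between the two. Since $L$ is large and $s\ge10\delta$,
$$Z=\operatorname{Sh}_s(x,g\ell)\cup\operatorname{Sh}_s(x,g'\ell).$$
By (5.1), $Z=gK\cup g'K$. Hence $Z\setminus g'O\subset gK$, as required.

This proves Proposition 3.1, and with it Theorem A. ∎
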